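\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}

\def\BR{{\mathbb{R}}}
\def\BZ{{\mathbb{Z}}}
\def\supp{\operatorname{supp}\nolimits}
\def\Mod{\operatorname{Mod}\nolimits}

\title[Artin groups which are not Helly]
{Artin groups and mapping class groups which are not Helly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Artin groups of types $\tilde E_6$, $\tilde E_7$ and
$\tilde E_8$ are not Helly groups, and that neither are the mapping class
groups of surfaces of genus at least $3$. This remains true after
multiplying by a free abelian group and passing to a subgroup of finite
index. In particular none of these groups is a Garside group, a conclusion
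which also holds in type $\tilde D_n$. For Artin groups, the obstruction is
found in the centralizer of a power of a Coxeter element, which is computed
with the dual braid monoid.
\end{abstract}
\maketitle

{\flushleft \bf Introduction}

A connected graph is {\em Helly} if every family of pairwise intersecting
balls has a common vertex. A group is {\em Helly} if it acts geometrically
(properly and cocompactly) on a locally finite Helly graph. Such a group is
biautomatic and satisfies the Farrell-Jones conjecture. Hyperbolic groups and
cocompactly cubulated groups are examples \cite{helly}. So are Garside groups,
as Huang and Osajda discovered \cite{HO}: their balls are intervals in a
lattice. The Helly property may therefore be regarded as the geometric part
of a Garside structure. Whether all Artin groups and all mapping class groups
have it is asked in \cite{helly} (see also \cite{HO}). The goal of this
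article is to answer both questions.

The evidence was favourable. Artin groups of type FC are Helly \cite{HO}. If
$A$ is of type $\tilde A_n$ or $\tilde C_n$, then $A\times\BZ$ is Helly
\cite{Ha2}, and Haettel and Huang proved that $A\times\BZ$ is a Garside group
for a class of Artin groups which contains type $\tilde A_n$ \cite{HH}.
Mapping class groups act geometrically on injective metric spaces, the
continuous counterparts of Helly graphs \cite{HHP}. Finally, Bessis' dual braid
monoid \cite{bessis}, in which the generators are all the reflections and the
Garside element is a Coxeter element, has been adapted to affine types by Digne
\cite{digne} and by McCammond and Sulway \cite{MS}. It embeds every affine
Artin group in a group which satisfies all the Garside axioms except the
finiteness of the set of simple elements.

We use the dual monoid to show that, in general, finiteness cannot be recovered
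by any other construction. The term {\em Garside group} always includes this
finiteness.

\begin{theoA}
Let $A$ be an Artin group and let $m\geq 0$.
\begin{itemize}
\item[(1)] If $A$ is of type $\tilde E_6$, $\tilde E_7$ or $\tilde E_8$, no
subgroup of finite index in $A\times\BZ^m$ is Helly.
\item[(2)] If $A$ is of one of these types, or of type $\tilde D_n$ with
$n\geq 4$, no subgroup of finite index in $A\times \BZ^m$ is a Garside group.
\end{itemize}
\end{theoA}

Thus, among the irreducible simply laced affine types, $A\times\BZ$ is a
Garside group exactly in type $\tilde A$. The obstruction which emerges from
the proof applies just as well to surfaces.

\begin{theoB}
Let $\Sigma$ be a connected oriented surface of finite type, either of genus
at least $3$, or of genus $2$ with at least two punctures or boundary
components. For all $m\geq 0$, no subgroup of finite index in
$\Mod(\Sigma)\times\BZ^m$ is Helly.
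\end{theoB}

Here is the mechanism. Conjugation by a Coxeter element $c$ preserves the dual
normal form, so the centralizer of a power of $c$ can be read off the simple
elements. In type $\tilde E_n$ it sits in a product of three annular braid
groups, and it contains a copy $\Lambda$ of the root lattice which has finite
index in its own centralizer. If the group is Helly, translation length is an
$\ell^\infty$ norm on $\Lambda\otimes\BR$. We show that every simple root is
then proportional to some $x_a$ or $x_a\pm x_b$, and that the way in which these
forms share coordinates is governed by the Dynkin diagram. This is
incompatible with the diagram $E_6$, for much the same reason that $E_6$ is not
a generalized line graph \cite{CGSS}.

The closest earlier result is due to Hoda \cite{hoda}, who characterized the
crystallographic Helly groups by means of $\ell^\infty$ norms. His
non-examples are virtually Helly. The group of Hughes and Valiunas \cite{HV}
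acts geometrically on an injective space and fails to be Helly because it is
not biautomatic. Our general plan, which is to compare flats along their
intersections, comes from the known obstructions to cubulation
\cite{HP,WW,HJP,Ha1}, and the use of the lantern relation recalls the proof
that most mapping class groups are not CAT(0) \cite{KL,bridson}. An Artin group which is
not CAT(0) has recently been announced \cite{OA1}. This does not decide the
present question, since Helly groups need not be CAT(0) \cite{OA2}.

The article is organized as follows.

In the first section, we study certain abelian subgroups of a Helly group,
and the hyperplanes along which their centralizers branch.

In the second section, we show that a coordinate which is not involved in such
a hyperplane extends to a character of its centralizer. This is the only place
where the discreteness of the graph is used.

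The third section turns these results into a combinatorial criterion.

The fourth section is devoted to the dual monoids of types $\tilde D$ and
$\tilde E$, and contains the proof of Theorem A.

The last section contains the proof of Theorem B and a few problems.

An appendix collects what we need about injective spaces and Dehn twists.

\section{Frames}

\subsection{Frames and walls}
We write $Z(S)$ for the centralizer of a subset $S$ of a group $G$.

\begin{defi}
A {\sf frame} of $G$ is a basis $(z_i)_{i\in N}$ of a finitely generated free
abelian subgroup $\Lambda$, such that every subgroup of finite index in $\Lambda$ has
finite index in its centralizer.

An index $j$ is a {\sf wall} if there exists $g\in G$, called a {\sf witness},
which commutes with all $z_i$ for $i\neq j$, and such that no non-zero power of
$g$ commutes with a non-zero power of $z_j$.

The wall $j$ is {\sf thin} if, for every $M\geq 1$, the group
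$B=\langle z_i^M \mid i\neq j\rangle$ is such that $Z(B)/B$ is virtually free.
\end{defi}

The example to keep in mind is the family of Dehn twists about a pants
decomposition of a surface.

We set $V:=\Lambda\otimes\BR$, and use additive notation in $V$. We denote by
$(\alpha_i)$ the basis dual to $(z_i)$, and we set $H_j:=\ker\alpha_j$.

Until the end of section 2, the group $G$ acts geometrically on a locally
finite Helly graph $\Gamma$, the space $X\supset\Gamma$ is the injective space
of Theorem \ref{hull}, and a frame is fixed. For $g\in G$, we set
$\|g\|:=\lim_n d(x,g^nx)/n$. This does not depend on $x$, and
$\|g\|\leq d(x,gx)$.

\subsection{The cube}
We begin with a form of the flat torus theorem (compare \cite{DL}).

\begin{lemma}
\label{exact}
The function $\|\cdot\|$ extends to a norm on $V$. There exists $o\in X$ such
that $d(o,\mu o)=\|\mu\|$ for all $\mu\in\Lambda$.
\end{lemma}

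\begin{proof}
By Lemma \ref{displace}, $\Lambda$ acts geometrically on a geodesic subspace of
$X$. Hence $\|\cdot\|$ is the stable norm of a metric on $\Lambda$ which is
quasi-isometric to a word metric. Given $x$ and $\varepsilon\in(0,1)$, there is
therefore $r$ such that $d(x,\mu x)\leq 2r+(1+\varepsilon)\|\mu\|$ for all $\mu$.
Lemma \ref{select} provides $o_\varepsilon$ with
$d(o_\varepsilon,\mu o_\varepsilon)\leq(1+\varepsilon)\|\mu\|$. By Lemma
\ref{displace}, these points may be translated by $\Lambda$ into a fixed
compact set. Take a limit point as $\varepsilon\to 0$.
\end{proof}

We call such a point $o$ {\sf exact} for $\Lambda$.

\begin{lemma}
\label{key}
Let $J$ be a set of at most two walls, with commuting witnesses $g_j$. Let
$H_J:=\bigcap_{j\in J}H_j$. Consider finitely many pairwise intersecting closed
balls of $V$. Assume that their centres lie in $H_J$, with the following
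possible exceptions: for each $j\in J$, one centre may lie outside $H_j$,
provided that its ball meets $H_j$ and that it lies in $H_l$ for
$l\in J-\{j\}$.

Then the balls have a common point in $H_J$.
\end{lemma}

\begin{proof}
Let $K_0:=\langle z_i\mid i\notin J\rangle$ and $K_j:=\langle g_j,z_j\rangle$
for $j\in J$. These groups commute with one another. Let $K$ be their product,
and let $|\cdot|$ be the word length for the given generators. Any $k\in K$ is a
product of factors $k_0\in K_0$, $k_j\in K_j$ whose lengths add up to $|k|$.
Let $o$ be exact, and let $C$ be its largest displacement by a generator of $K$.
If $\mu\in\Lambda$ commutes with $k$, then $d(\mu o,k\mu o)\leq C|k|$.

Dilate the picture by a large factor $t$. Move the centres into $\Lambda$,
keeping them in the same $H_j$'s, and increase the radii, both by amounts bounded
independently of $t$. We may do this so that the balls still intersect pairwise,
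and so that the exceptional ball for $j$ contains a point of $\Lambda\cap H_j$.
We claim that, for any two centres $\mu,\mu'$ with radii $r,r'$,
$$d(\mu o,k\mu'o)\leq r+r'+C|k|\quad\text{for all $k\in K$.}$$
Indeed, a factor of $k$ which commutes with $\mu$ or with $\mu'$ may be removed
at the cost of $C$ times its length. This removes all the factors, unless
$\mu=\mu'$ is the exceptional centre for some $j$. In that case $k_j$ remains. It
commutes with a point of $\Lambda\cap H_j$ at distance at most $r$ from $\mu$,
so $d(\mu o,k_j\mu o)\leq 2r+C|k_j|$.

By Lemma \ref{select}, the balls $B(\mu o,r)$ of $X$ have a common point which is
moved at most $C$ by the generators of $K$. By Lemma \ref{displace}, this point is at
bounded distance from $Z(K)o$, the bound being independent of $t$. Since
$K\supset\Lambda$, the group $Z(K)\cap\Lambda$ has finite index in $Z(K)$, and it is
contained in $H_J$ by the definition of a witness. Divide by $t$ and let
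$t\to\infty$.
\end{proof}

For $J=\varnothing$, the lemma says that the normed space $V$ is injective. By
Nachbin's theorem \cite{nachbin}, there is a basis $(x_a)$ of $V^*$ such that
$\|\cdot\|=\max_a|x_a|$. The $x_a$ are unique up to order and sign, and we call
them the {\sf coordinates} of the frame. If $x$ is a coordinate, we write $e_x$
for the corresponding vector of the dual basis. The {\sf support}
$\supp\alpha$ of a linear form is the set of coordinates $x$ (up to sign) such that
$\alpha(e_x)\neq 0$.

\subsection{The equation of a wall}
In the language of \cite{MP}, Lemma \ref{key} says that walls are weakly
externally hyperconvex. The shape of such hyperplanes is easy to determine.

\begin{prop}
\label{wall}
If $j$ is a wall, then $\alpha_j$ is proportional to some $x_a$, or to some
$x_a\pm x_b$ with $a\neq b$.
\end{prop}

\begin{proof}
Write $\alpha_j=\sum c_ax_a$, choosing the signs so that $c_a\geq 0$, and write $e_a$
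for $e_{x_a}$. Assume that the conclusion fails. We find an index $a_0$ with
$c_{a_0}>0$ and, for each $a\neq a_0$, a unit vector $h_a\in H_j$ such that
$x_a(h_a)=1$ and $|x_{a_0}(h_a)|<1$.

If the largest coefficient occurs only once, let $a_0$ be its index and let
$h_a:=e_a-(c_a/c_{a_0})e_{a_0}$. Otherwise, say $c_1=c_2$ are largest. There
is a third index $a_0$ in the support. Let $h_1:=e_1-e_2$, and
$h_a:=e_a-(c_a/c_1)e_1$ for $a\neq 1,a_0$.

The support has at least two elements, so the ball
$B((1+\varepsilon)e_{a_0},1)$ meets $H_j$ for small $\varepsilon>0$. For large
$R$, this ball and the balls $B(\pm Rh_a,R)$ intersect pairwise. By Lemma
\ref{key}, they have a common point in $H_j$. Its coordinates $x_a$, $a\neq a_0$,
vanish, so it is $0$. But $0$ is not in the first ball.
\end{proof}

\begin{prop}
\label{commute}
If two walls $j\neq l$ have commuting witnesses, the supports of $\alpha_j$ and
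$\alpha_l$ are disjoint or equal. When they are equal, they have two elements.
\end{prop}

\begin{proof}
Suppose that the supports meet and are different. Up to signs and to exchanging $j$
and $l$, we have $H_j=\{x_1=x_2\}$, and $H_l$ is $\{x_2=0\}$ or $\{x_2=x_3\}$.

In the first case, the ball $B(2e_1,1)$ is centred in $H_l$ and meets $H_j$, but
it does not meet $H_j\cap H_l$. In the second case, consider also the ball
$B(e_1+e_2-e_3,1)$, which is centred in $H_j$ and meets both $H_l$ and the first
ball. On $H_j\cap H_l$, the first ball forces $x_2=1$ and the second forces
$x_2=0$. Both cases contradict Lemma \ref{key}.

The last statement holds because $\alpha_j$ and $\alpha_l$ are linearly independent.
\end{proof}

\section{Characters}

\subsection{Axes}
The next lemma is a special case of results of Haettel \cite{Ha3}. We include a
short proof.

\begin{lemma}
\label{axis}
Let $z\in\Lambda-\{1\}$. There exist a vertex $y$ of $\Gamma$ and $n>0$ such that
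$d(y,z^ny)=n\|z\|$.
\end{lemma}

\begin{proof}
Let $\ell:=\|z\|$, choose a vertex $p_0$, and set
$p_i:=z^{\lfloor i/\ell\rfloor}p_0$. By Lemma \ref{exact}, there is an integer $C$
such that $d(p_i,p_{i'})\leq|i-i'|+C$. Starting from $q_0:=p_0$, the Helly
property allows us to choose successive vertices $q_i$ with
$$d(q_{i-1},q_i)\leq 1,\qquad d(q_i,p_{i'})\leq i'-i+C\quad\text{for all $i'\geq i$.}$$
They lie in finitely many $\langle z\rangle$-orbits, say $r$.

Any $r$ consecutive steps of this path contain a piece of $a\leq r$ steps going
from a vertex $y$ to some $z^ny$. Cut this piece out of $(q_0,\dots,q_i)$,
translate the rest by $z^{-n}$, and repeat until fewer than $r$ steps remain. The
sum of the numbers $a-n\ell$ is bounded independently of $i$, while the number of
pieces tends to infinity. Since $a\geq |n|\ell$, these numbers are non-negative
and take finitely many values. One of them is therefore $0$.
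\end{proof}

\subsection{Directions which cost nothing}
Let $z\in\Lambda-\{1\}$ and $\ell:=\|z\|$. For points $p,q\in X$ which are moved
exactly $\ell$ by $z$, we set
$$\delta(p,q):=\lim_{n\to+\infty}\bigl(d(p,z^nq)-n\ell\bigr),\qquad
\rho(p,q):=\delta(p,q)+\delta(q,p).$$
The sequence is non-increasing, and $|\delta(p,q)|\leq d(p,q)$. The function $\delta$ is
invariant by $Z(z)$, vanishes on the diagonal and satisfies the triangle
inequality. So $\rho$ is a pseudo-metric, and
\begin{equation}
\label{add}
\rho(p,p')=0\quad\Rightarrow\quad\delta(p,q)=\delta(p,p')+\delta(p',q).
\end{equation}
Replacing $z$ by a positive power does not change $\delta$. Changing $p$ modifies
the function $g\mapsto\delta(p,gp)$ on $Z(z)$ by a bounded amount.

Say that a form $\pm x_a$ is {\sf critical} if it takes the value $\ell$ at $z$.
If $o$ is exact, then for all $\mu\in\Lambda$,
\begin{equation}
\label{crit}
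\delta(o,\mu o)=\max\{x(\mu)\mid x\text{ is critical}\}.
\end{equation}

Now let $j$ be a thin wall, let $B:=\Lambda\cap H_j$ and $L:=Z(B)$. Let $x$ be a
coordinate which is not in $\supp\alpha_j$. Then $e_x\in H_j$. By approximating
the direction of $e_x$, we choose $z\in B$ such that $x$ is the only critical
form.

\begin{lemma}
\label{bounded}
The pseudo-metric $\rho$ is bounded on $Lo$.
\end{lemma}

\begin{proof}
By (\ref{crit}), we have $\delta(\mu o,\mu'o)=x(\mu')-x(\mu)$ on $\Lambda o$.
In particular $\rho$ vanishes there.

By Lemma \ref{displace}, $L$ acts geometrically on an injective subspace
$Y\ni o$. As the wall is thin, $Y/B$ is quasi-isometric to a tree, and the orbit
of $z_j$ in it is a quasi-geodesic. So there is $r$ with the following property:
for every $r'$, if $n$ is large enough, any path in $Y$ from the
$r'$-neighbourhood of $z_j^nBo$ to the $r'$-neighbourhood of $z_j^{-n}Bo$ passes
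within $r$ of $Bo$.

Let $p\in Lo$. Set $r':=d(o,p)+\ell+1$, and take $n$ as above. Choose
$\mu_\pm\in z_j^{\pm n}\langle z\rangle$ with $|x(\mu_\pm)|\leq\ell$. Then
$\delta(\mu_\pm o,p)$ and $\delta(p,\mu_\pm o)$ are less than $r'$. For large
$k$, the three balls of $Y$
$$B(z^kp,k\ell),\qquad B(z^{-k}p,k\ell),\qquad B(\mu_+o,r')$$
therefore have a common point, and the same is true with $\mu_-$. The
intersection of the first two balls is path connected, so it contains a point within $r$ of
some $bo$, with $b\in B$. This gives $\delta(bo,p)\leq r$ and $\delta(p,bo)\leq r$.
Hence $\rho(o,p)\leq 2r$.
\end{proof}

So far, $g\mapsto\delta(o,go)$ is only a quasi-morphism on $L$. We now use the
local finiteness of $\Gamma$.

\begin{lemma}
\label{hom}
There is a homomorphism $\chi_x:L\to\BR$ such that $\chi_x(g)-\delta(o,go)$ is
bounded.
\end{lemma}

\begin{proof}
After replacing $z$ by a power, Lemma \ref{axis} gives a vertex $y$ with
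$d(y,zy)=\ell$. By Lemma \ref{bounded}, $\rho$ is bounded on $Ly$. Let us show
that the relation $\rho=0$ has finitely many classes in $Ly$.

We have $\rho(p,zp)=0$ and $\delta(y,zp)=\delta(y,p)+\ell$. So there is an integer
$R$ such that each class contains a vertex $p$ with $\delta(y,p)<R$ and
$\delta(p,y)<R$. For large $k$, the balls $B(z^kp,k\ell)$, $B(z^{-k}p,k\ell)$ and $B(y,R)$ of
$\Gamma$ intersect pairwise. Let $m(p)$ be a common vertex; it remains one when
$k$ increases. If $m(p)=m(p')$, then $d(z^{-k}p,z^kp')\leq 2k\ell$ for large $k$,
so $\delta(p,p')\leq 0$. By symmetry, $\rho(p,p')=0$. The number of classes is
thus at most the cardinality of $B(y,R)$.

Let $p_1,\dots,p_s$ represent the classes, and set
$b(q):=\frac1s\sum_i\delta(p_i,q)$ for $q\in Ly$. Any $g\in L$ permutes the
classes. By (\ref{add}), $\chi_x(g):=b(gq)-b(q)$ does not depend on $q$. So
$\chi_x$ is a homomorphism. Finally, $b-\delta(y,\cdot)$ is bounded.
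\end{proof}

\subsection{Crossing a wall}
We keep the same notation.

\begin{prop}
\label{cross}
The character $\chi_x$ coincides with $x$ on $\Lambda$. Suppose that, by replacing
$z_j$ with some $u\in G$, we obtain another frame in which $j$ is a wall. Denote
its attributes by $\Lambda'$, $V'$, $\alpha_i'$. Then the linear form $x'$ on $V'$
defined by $\chi_x$ is a coordinate, it is not in $\supp\alpha_j'$, and
$e_{x'}=e_x$ in $H_j=V\cap V'$.
\end{prop}

\begin{proof}
The first statement follows from (\ref{crit}). Apply (\ref{crit}) to the new frame,
with a point which is exact for $\Lambda'$. The maximum of the critical forms
of $V'$ is at bounded distance from the linear form $x'$. So $x'$ is the only
critical form.

If $x'$ were in $\supp\alpha_j'$, Proposition \ref{wall} and the relation
$\alpha'_j(z)=0$ would give either $x'(z)=0$ or a second critical form.

The two norms agree on $H_j$, and so do $x$ and $x'$. Both $e_x$ and $e_{x'}$ are
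the centre of symmetry of the compact set $\{h\in H_j\mid\|h\|=x(h)=1\}$.
\end{proof}

\section{Twist systems}

\subsection{Definition}
In this section $G$ is an arbitrary group. Suppose we are given:
\begin{itemize}
\item a frame $(z_i)_{i\in N}$, and a graph with vertex set $I\subset N$;
\item a subset $I_0\subset I$ and, for each $j\in I_0$, a set $U_j\subset G$
which contains $z_j$ and is stable under conjugation by $\langle U_j\rangle$.
\end{itemize}
Let $J\subset I_0$ consist of at most two vertices, not adjacent to each other. A
{\sf $J$-modification} is a family obtained from $(z_i)$ by replacing each $z_j$,
$j\in J$, with an element of $U_j$.

\begin{defi}
These data form a {\sf twist system} if:
\begin{itemize}
\item[(T1)] Every $J$-modification is a frame, in which each $j\in J$ is a thin
wall with a witness in $U_j$.
\item[(T2)] If $j\neq l$ in $I_0$ are not adjacent, $U_j$ commutes with $U_l$.
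\item[(T3)] For $j\in I_0$, the group $\langle U_j\rangle$ contains an element
$\partial_j=\prod_{i\in N}z_i^{m_i}$ such that, for $k\in I$, we have $m_k\neq 0$
exactly when $k$ is adjacent to $j$.
\item[(T4)] If $|J|\leq 1$ and $k\in I$ is adjacent to all elements of $J$, then
$k$ is a wall of every $J$-modification.
\end{itemize}
The system is {\sf full} if {\rm (T4)} also holds when $|J|=2$.
\end{defi}

A twist system of $G$ gives one of $G\times\BZ^m$, with the same graph: add a basis
of $\BZ^m$ to the frame.

\subsection{Supports}
Fix a twist system, and assume that a subgroup $G_0$ of finite index $M$ acts
geometrically on a locally finite Helly graph. We may assume that $G_0$ is normal. Taking
$M$-th powers turns frames, witnesses and thin walls of $G$ into frames, witnesses
and thin walls of $G_0$, without changing $V$. So the previous sections apply to
all modifications.

\begin{lemma}
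\label{flip}
Let $j\in I_0$ be adjacent to $k$, and assume that $\alpha_j$ and $\alpha_k$ have
disjoint supports. Then $\supp\alpha_k$ consists of a single coordinate $x$.
Moreover, there is a $\{j\}$-modification, with coordinates $x'\neq x''$, such that
$$\supp\alpha_j'=\{x''\},\qquad\supp\alpha_k'=\{x',x''\},\qquad e_{x'}=e_x.$$
If the system is full, the same holds when we start from an $\{l\}$-modification,
where $l\neq j$ is adjacent to $k$ and not to $j$.
\end{lemma}

\begin{proof}
Write $\alpha_k=\sum c_xx$ and let $\chi:=\sum c_x\chi_x$, the sums being over
$\supp\alpha_k$. By (T1), the group $K:=\langle U_j\rangle$ commutes with the $z_i$,
$i\neq j$. So $\chi$ is defined on $K_0:=K\cap G_0$, and $\partial_j$ is central
in $K$. The transfer
$$\psi(g):=\sum_{h\in K/K_0}\chi(hg^Mh^{-1})$$
is a homomorphism $K\to\BR$. By (T3), $\chi(\partial_j^M)=Mm_k\neq 0$, so
$\psi\neq 0$. Since $U_j$ generates $K$ and is stable under conjugation, there is
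$u\in U_j$ with $\kappa:=\chi(u^M)/M\neq 0$.

Replace $z_j$ with $u$. With the notation of Proposition \ref{cross}, we have
$$\alpha_k'=\sum c_xx'-\kappa\,\alpha_j',$$
as we see by evaluating on the new frame. The $x'$ are distinct coordinates, and none of them is
in $\supp\alpha_j'$. Hence
$$|\supp\alpha_k'|=|\supp\alpha_k|+|\supp\alpha_j'|.$$
By (T4) and Proposition \ref{wall}, this is at most $2$, which gives the result.

The proof of the last statement is the same, because $\partial_j$ does not involve
$z_l$.
\end{proof}

\begin{prop}
\label{rules}
The supports $S_k:=\supp\alpha_k$, $k\in I$, obey the following rules.
\begin{itemize}
\item[(1)] Each $S_k$ has one or two elements. The union of any $r$ of them has at
least $r$ elements.
\item[(2)] If $j\neq l$ in $I_0$ are not adjacent, then $S_j$ and $S_l$ are disjoint
or equal.
\item[(3)] If $j\in I_0$ is adjacent to $k$ and $|S_k|=2$, then $S_j$ meets $S_k$.
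\item[(4)] If the system is full, and if $j\neq l$ in $I_0$ are adjacent to $k$ but
not to each other, then $S_j$ or $S_l$ meets $S_k$.
\end{itemize}
\end{prop}

\begin{proof}
Rule (1) follows from Proposition \ref{wall} and the linear independence of the
$\alpha_k$. Rule (2) follows from Proposition \ref{commute}, and rule (3) from Lemma
\ref{flip}.

Suppose that (4) fails. Apply Lemma \ref{flip} to $j$ and $k$. In the new frame,
$\supp\alpha_k'=\{x',x''\}$. By the last statement of that lemma, with the roles of $j$
and $l$ exchanged, $\supp\alpha_l'$ must meet $\{x',x''\}$. It does not contain $x''$,
by Proposition \ref{commute}, because $\supp\alpha_j'=\{x''\}$. It does not contain
$x'$, because $\alpha_l$ and $\alpha_l'$ agree on $H_j$, so that
$\alpha_l'(e_{x'})=\alpha_l(e_x)=0$. This is a contradiction.
\end{proof}

\subsection{Three forbidden graphs}

\begin{theo}
\label{criterion}
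Let $G$ be a group with a twist system.
\begin{itemize}
\item[(1)] Assume that the system is full, that its graph is a Dynkin diagram $E_n$,
and that $I_0$ contains all vertices except perhaps the branch vertex. Then $G$ is not
virtually Helly.
\item[(2)] Assume that the system is full, that $I_0=I$, and that the graph consists
of a $4$-cycle and of a vertex adjacent to the four others. Then $G$ is not virtually
Helly.
\item[(3)] Assume that some vertex has three pairwise non-adjacent neighbours in
$I_0$. Then no subgroup of finite index in $G$ is a Garside group.
\end{itemize}
\end{theo}

\begin{proof}
We argue by contradiction, using the rules of Proposition \ref{rules}.

(1) Let $k$ be the branch vertex. If $|S_k|=2$, the supports of its three neighbours
meet $S_k$. If $|S_k|=1$, at least two of them do, by rule (4). In both cases two
neighbours $j,l$ share a coordinate. So $S_j=S_l$, and this set has two elements. One
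of these vertices, say $j$, has a neighbour $i\neq k$. Then $S_i$ meets $S_j=S_l$ by rule
(3), and $S_i=S_l$ by rule (2). This contradicts rule (1).

(2) Let $0$ be the central vertex, and let $1,2,3,4$ be the cycle. The union of the
five supports has at least five elements.

Assume that $|S_0|=2$. Each $S_i$ meets $S_0$, so it has at most one element outside $S_0$.
At least three such elements are needed. Up to symmetry, $S_1$ and $S_3$ provide two
different ones. They are then disjoint, of size $2$, and their union contains $S_0$.
By rule (3), each of $S_2$, $S_4$ meets both, so it is contained in their union. There are only
four coordinates in all.

Assume that $|S_0|=1$. By rule (3), each $S_i$ contains $S_0$ or is a singleton. So each has
exactly one element outside $S_0$, and these four elements are distinct. By rule (4), we may
assume that $S_1$ and $S_2$ contain $S_0$. By rule (2), $S_3$ does not. Then $|S_2|=2$ and
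$S_3\cap S_2=\varnothing$, which contradicts rule (3).

(3) A Garside group, with Garside element $\Delta$, acts geometrically on a Helly graph
whose vertices are its elements, with
$d(1,g)=\max(\sup g,\sup g^{-1})$ \cite{HO}. Here $\sup g$ is the least integer $r$
such that $g$ divides $\Delta^r$. Let $s(g):=\lim_n\sup(g^n)/n$, so that
$\|g\|=\max(s(g),s(g^{-1}))$.

Some positive power $z$ of $\Delta$ is central in the Garside group, and we may assume that
it lies in $\Lambda$. It lies in $H_k$ for every wall $k$. For large $n$, we have
$\|z^n\mu\|-n\|z\|=s(\mu)$. By (\ref{crit}), $s$ is the maximum of the forms which are
critical at $z$. These forms thus suffice to compute the norm. So the signs may be chosen
in such a way that all coordinates have the same non-zero value at $z$.

It follows that each $\alpha_k$, $k\in I$, is proportional to a difference $x_a-x_b$. All
supports have two elements, and no two of them are equal. By rules (2) and (3), the three
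neighbours have pairwise disjoint supports, all of which meet a set with two elements.
\end{proof}

\section{The dual monoids of types $\tilde D$ and $\tilde E$}

Let $W$ be the affine Weyl group of type $\tilde D_n$ or $\tilde E_n$, acting on
Euclidean $n$-space. Let $A$ be its Artin group, $T$ its set of reflections and $c$ a
Coxeter element. We set
$$(p_1,p_2,p_3):=(2,2,n-2)\ \text{in type $\tilde D_n$},\qquad
(2,3,n-3)\ \text{in type $\tilde E_n$}.$$

\subsection{The dual monoid and its completion}
Let $l_T$ be the length function with respect to $T$. As in \cite{bessis}, let $P$ be
the set of divisors of $c$:
$$P:=\{u\in W\mid l_T(u)+l_T(u^{-1}c)=l_T(c)\}.$$
It defines a monoid and a group $\mathbf G(P)$, generated by $P$, with the relations
$u\cdot u'=uu'$ whenever $u,u',uu'\in P$ and the lengths add up. We use the same letter
for an element of $P$ and for the corresponding generator.

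The isometry $c$ translates a line, its {\sf axis}, and some power of $c$ is a
translation along this line. A reflection is {\sf horizontal} if its mirror is parallel
to the axis. The poset $P$ is not a lattice. McCammond and Sulway complete it by adding
to the generators finitely many {\sf factored translations}, of length $2/3$. Let $\hat P$ be the set of
divisors of $c$ for the new length function, and let $\hat A:=\mathbf G(\hat P)$.
We quote the following from \cite[Theorems A, B, C and \S\S 5--9]{MS}; see also the
summary in \cite{PS}.

\begin{theo}[McCammond-Sulway]
\label{ms}
\
\begin{itemize}
\item[(1)] We have $\mathbf G(P)\simeq A$.
\item[(2)] The poset $\hat P$ is a balanced lattice. It is the set of simple elements of a
Garside structure of infinite type on $\hat A$, with Garside element $c$.
\item[(3)] A reduced factorization of $c$ consists either of reflections, or of horizontal
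reflections and factored translations. The partial products of the factorizations of the second kind form a set
$P_F$, with $\hat P=P\cup P_F$. The elements of $P-P_F$ have a non-empty fixed space, which is
not invariant by translations along the axis.
\item[(4)] The group $F:=\mathbf G(P_F)$ is a product $F_1\times F_2\times F_3$, where $F_i$ is
the Artin group of type $B_{p_i}$, and $P_F$ is the product of the sets of simple elements of
their dual monoids. In $F_i$, the factored translations are the atoms which are conjugate to the
special generator, and the other atoms are horizontal reflections. The set $P$ contains
translations of length $2$. Each of them is a product of three factored translations, one in each
$F_i$.
\item[(5)] The groups $A$ and $F$ embed in $\hat A$. Their intersection is generated by the
horizontal reflections and the translations in $P$.
\end{itemize}
\end{theo}

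\subsection{The centralizer of a power of $c$}
The next argument is the one used for the Birman-Ko-Lee monoid in \cite{BDM}, and for
the centre of $A$ in \cite{MS}.

\begin{lemma}
\label{central}
Let $k\neq 0$.
\begin{itemize}
\item[(1)] The centralizer of $c^k$ in $A$ is contained in $A\cap F$.
\item[(2)] If $u\in P-P_F$, no non-zero power of $u$ commutes with $c^k$ in $A$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $c^k$ is a translation in $W$. Conjugation by $c^k$ maps normal forms to
normal forms. An element of $\hat A$ therefore commutes with $c^k$ only if all terms of its normal
form do. By Theorem \ref{ms} (3), no element of $P-P_F$ does. This proves (1).

For (2), it suffices to check that $(u,\dots,u)$ is a normal form, that is, that no atom $r$
divides both $u$ and $u^{-1}c$. A reduced factorization of $c$ which has $u$ as a partial product
consists of reflections. So $r$ would be a reflection. As $T$ is stable under conjugation, $u$ would
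have a reduced factorization ending with $r$, and $c$ would have one containing $rr$. This is absurd.
\end{proof}

\subsection{A root lattice}
Choose a translation $t=\tau_1\tau_2\tau_3$ in $P$, with $\tau_i\in F_i$. We complete $\tau_i$ to
a standard generating set $\tau_i,\sigma_{i,1},\dots,\sigma_{i,p_i-1}$ of $F_i$, consisting of
atoms, in such a way that
$$c=t\,\prod_i\sigma_{i,1}\cdots\sigma_{i,p_i-1}.$$
Let $I_0$ be the set of the pairs $(i,a)$ with $1\leq a<p_i$, and let $I:=I_0\cup\{\star\}$. We
join $\star$ to each $(i,1)$, and $(i,a)$ to $(i,a+1)$. This is the Dynkin diagram $D_n$ or $E_n$.

The group $F_i$ is the group of mapping classes of a disc with punctures $0,\dots,p_i$ which fix
the puncture $0$. The element $\sigma_{i,a}$ is the half twist which exchanges $a$ and $a+1$. Set
$$J_{i,1}:=\tau_i,\qquad J_{i,a+1}:=\sigma_{i,a}J_{i,a}\sigma_{i,a}.$$
These elements commute, and $J_{i,1}\cdots J_{i,a}$ is the Dehn twist about the round curve
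$\gamma_{i,a}$ which encloses $0,\dots,a$. For $a=p_i$, it is the boundary twist, which equals
$(\tau_i\sigma_{i,1}\cdots\sigma_{i,p_i-1})^{p_i}$. The curves $\gamma_j$, $j\in I_0$, form a pants
decomposition of the three discs.

The {\sf winding numbers} of an element of $F$ are the exponent sums of $\tau_1$, $\tau_2$ and
$\tau_3$ in it. By Theorem \ref{ms}, the three winding numbers of an element of $A\cap F$ are equal.
Let $Q$ be the group of the products $\prod J_{i,a}^{m_{i,a}}$ whose winding numbers are equal. It has the
basis
$$y_\star:=t,\qquad y_{i,a}:=J_{i,a+1}J_{i,a}^{-1}.$$
We let $\beta_j$, for $j\in I$, be the linear form on $Q$ such that $(\beta_j(y_k))$ is the
Cartan matrix of $I$. Explicitly, $\beta_{i,a}=m_{i,a+1}-m_{i,a}$. For $j\in I_0$ and $\mu\in Q$,
we have the Bernstein relations (compare \cite{lek}):
\begin{equation}
\label{bern}
\sigma_j\mu=\mu\sigma_j\ \text{ if }\beta_j(\mu)=0,\qquad
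\sigma_j\mu\sigma_j=\mu y_j\ \text{ if }\beta_j(\mu)=-1.
\end{equation}
They hold because $\sigma_{i,a}$ commutes with $J_{i,a}J_{i,a+1}$ and with all the other $J$'s. In
particular, if $k$ is adjacent to $j\in I_0$, then
\begin{equation}
\label{yj}
y_j=\sigma_j\cdot y_k\sigma_jy_k^{-1}.
\end{equation}
By induction along the arms of the diagram, $Q\subset A$.

Now write $t=v'v$ as a product of two reflections of $P$, and set $\sigma_\star:=v$. The mirrors of $v$
and $v'$ are orthogonal to the translation vector of $t$. They are not parallel to the axis, since $c$ is
the product of $t$ and of horizontal reflections.

\begin{lemma}
\label{star}
In $A$, the elements $\sigma_j$, $j\in I$, satisfy the braid relations of the diagram $I$, and
$\sigma_\star$ commutes with $\ker\beta_\star$.
\end{lemma}

\begin{proof}
Let $r$ be $v$ or $v'$, and let $s=\sigma_j$ with $j\in I_0$. Both appear in a reduced factorization
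of $c$, so $rs\in P$. Their mirrors are not parallel, so $rs$ has order $2$ or $3$. The dual relations,
$rs=sr$ in the first case and $rs=sr'=r'r$ in the second, imply the braid relation of this length. The order is
$2$ if and only if $s$ commutes with $t$ in $W$, and in that case $s$ commutes with $t$ in $A$. In view of the
structure of $F$, this happens exactly when $j$ is not adjacent to $\star$. This proves the first statement,
with $v$ or with $v'$.

Let $s:=\sigma_{i,1}$ and $y:=y_{i,1}$. We have $yt=ty=sts$ by (\ref{bern}). Hence
$$vyv=vt^{-1}\,sts\,v=(v'^{-1}sv')(vsv)=(sv's^{-1})(svs)=sts=yt.$$
In other words, $vy_{i,1}v^{-1}=y_{i,1}q$, where $q:=tv^{-2}$ does not depend on $i$.

So $v$ commutes with the elements $y_{i,1}y_{i',1}^{-1}$. It commutes with $y^2t=y(vyv)$, because $y$
commutes with $vyv$. It commutes with $y_{i,2}$, by (\ref{yj}), because $v$ and $q$ commute with
$\sigma_{i,2}$. By (\ref{yj}) again, it commutes with $y_{i,a}$ for $a\geq 3$. These elements generate
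$\ker\beta_\star$.
\end{proof}

\subsection{The twist system}
Choose $z_j\in Q$, for $j\in I$, such that $\beta_k(z_j)=M\delta_{jk}$ for a fixed $M>0$. For
$j\in I_0$, the element $z_j$ is a non-zero power of the twist about $\gamma_j$, multiplied by boundary
twists. The element $z_\star$ is a product of boundary twists with equal winding numbers, so it has a
non-zero power in common with $c$.

For $j\in I_0$, let $U_j$ be the set of the conjugates of $z_j$ and $\sigma_j$ by elements of
$\langle Q,\sigma_j\rangle$.

\begin{prop}
\label{system}
These data form a twist system of $A$, with $N=I$. In type $\tilde E_n$, it is full.
\end{prop}

\begin{proof}
Let $\Sigma_j$ be the four-holed sphere obtained by gluing the two pairs of pants adjacent to
$\gamma_j$. Up to boundary twists, which are central in $F$, each $u\in U_j$ is supported in $\Sigma_j$, and $u^2$
is a non-zero power of the twist about an essential curve of $\Sigma_j$. For $u=\sigma_j$, this curve
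crosses $\gamma_j$. Axiom (T2) follows, since non-adjacent vertices give subsurfaces with disjoint
interiors.

{\em Axiom} (T1). A $J$-modification corresponds to a new pants decomposition, and it is a basis of a free abelian
group of rank $n$. Any subgroup of finite index contains a non-zero power of $c$. By Lemma
\ref{central}, its centralizer in $A$ lies in $A\cap F$, where it preserves every curve of the
decomposition. The twists about these curves and about the three boundaries generate $\BZ^{n+2}$. The condition that
the winding numbers be equal cuts out a subgroup of rank $n$. By \ref{twists}, the centralizer is virtually $\BZ^n$,
and we have a frame.

Omit the index $j\in J$, and let $B$ be generated by powers of the other elements of the frame. It still contains a
power of $c$. The same argument shows that its centralizer maps to a virtually free group, with a kernel
commensurable with $B$. So $Z(B)/B$ is virtually free. If the $j$-th element of the frame is a conjugate of
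one of $z_j$, $\sigma_j$, the same conjugate of the other one is a witness.

{\em Axiom} (T3). By (\ref{yj}), $y_j\in\langle U_j\rangle$. Take $\partial_j:=z_j^2y_j^{-M}$. This is the
product of the $z_k$ for $k$ adjacent to $j$.

{\em Axiom} (T4). Let $k$ be adjacent to all elements of $J$. Since
$\langle Q,\sigma_j\rangle=\langle U_j\rangle Q$, the new $j$-th element is the conjugate of $z_j$ or
$\sigma_j$ by some $g_j\mu_j$, with $g_j\in\langle U_j\rangle$ and $\mu_j\in Q$. By (\ref{bern}), only
$\beta_j(\mu_j)$ matters.

Suppose that $J=\{j,l\}$ and that the diagram is $E_n$. One of the two vertices, say $j$, has a neighbour
$k'\neq k$. The map $(\beta_j,\beta_l)$ sends $y_k$ to $(-1,-1)$ and $y_{k'}$ to $(-1,0)$, so it maps $Q$ onto
$\BZ^2$. We may therefore take $\mu_j=\mu_l$.

In all cases we thus have a single $\mu$, and $(\prod g_j)\mu$ commutes with the $z_i$, $i\notin J$. After
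conjugating by this element and shrinking $J$, we may assume that the modification replaces each $z_j$,
$j\in J$, with $\sigma_j$. Set
$$u:=\sigma_k\prod_{j\in J}\sigma_j,\qquad g:=u^{|J|+2}.$$
The elements $\sigma_k$ and $\sigma_j$, $j\in J$, satisfy the braid relations of type $A_{|J|+1}$, and $g$ is the full
twist. So $g$ commutes with the $\sigma_j$. By (\ref{bern}) and Lemma \ref{star}, it commutes with $z_i$ for
$i\notin J\cup\{k\}$. It remains to see that no non-zero powers of $g$ and $z_k$ commute.

If $k\in I_0$, then $g$ is the Dehn twist about a curve which crosses $\gamma_k$, and this is clear. If
$k=\star$, then $u$ is a subword of a reduced factorization of $c$, so $u\in P$. In $W$, it is a Coxeter element of a
finite reflection subgroup which contains $v$. Its fixed space lies in the mirror of $v$, so $u$ commutes with no
translation along the axis. As some non-zero power of $c$ is central in $F$, we have $u\notin P_F$. We conclude by Lemma
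\ref{central} (2).
\end{proof}

Theorem A follows from Proposition \ref{system} and Theorem \ref{criterion} (1) and (3), applied to
$A\times\BZ^m$.

\section{Applications and problems}

\subsection{Mapping class groups}
Let us prove Theorem B. Take four pairs of pants $\Pi_1,\dots,\Pi_4$. Glue $\Pi_i$ to $\Pi_{i+1}$ along a curve
$\gamma_i$, the indices being taken modulo $4$, and glue $\Pi_1$ to $\Pi_3$ along a curve $\gamma_0$. The result has
genus $2$ and two holes. Under the hypothesis of the theorem, this pattern is part of a pants decomposition of $\Sigma$.

Let $(z_i)_{i\in N}$ consist of the twists about the curves of this decomposition and about the boundary
components. Let $I=I_0:=\{0,\dots,4\}$, two vertices being adjacent when their curves bound a common pair of
pants. This is the graph of Theorem \ref{criterion} (2). Each $\gamma_j$, $j\in I$, lies in a four-holed sphere
$\Sigma_j$ made of two of the $\Pi_i$. Let $U_j$ be the set of all Dehn twists about essential curves of $\Sigma_j$.

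Every modification comes from a pants decomposition, and every curve of a pants decomposition is crossed by a curve
which misses all the others. By \ref{twists}, this gives (T1) and (T4), including the case $|J|=2$. Axiom (T2) is clear.
Axiom (T3) is the lantern relation in $\Sigma_j$. We have a full twist system, and Theorem \ref{criterion} (2) applies to
$\Mod(\Sigma)\times\BZ^m$. \qed

\medskip
Since these groups do act geometrically on proper injective spaces \cite{HHP}, the use of discreteness in Lemma
\ref{hom} cannot be avoided.

\subsection{Problems}
We end with some questions which the criterion does not decide.

(1) Is $A\times\BZ$ Helly in type $\tilde D_n$? The rules of Proposition \ref{rules} are satisfied by the usual simple
roots $x_a-x_{a+1}$ and $x_{n-1}+x_n$.

(2) What happens in type $\tilde F_4$, where the finite diagram has no branch vertex?

(3) Which mapping class groups of genus $1$ are virtually Helly? What about genus $2$ with one puncture?

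(4) Are the Artin groups of type $\tilde E_n$ biautomatic? By Theorem A, a positive answer cannot come from a Helly graph.

\appendix
\section{Injective spaces and Dehn twists}

\subsection{Injective spaces}
A metric space is {\sf injective} if closed balls $B(p_i,r_i)$ have a common point as soon as
$d(p_i,p_{i'})\leq r_i+r_{i'}$ for all $i,i'$. Such a space is geodesic, and a non-empty intersection of closed balls in it
is again injective. The first statement below is from \cite[\S 6]{helly} and rests on \cite{lang}. The second is
\cite[Propositions 3.1 and 3.7]{lang}, for a space which is equal to its injective hull.

\begin{theo}
\label{hull}
\
\begin{itemize}
\item[(1)] If $G$ acts geometrically on a locally finite Helly graph, the vertex set embeds isometrically and equivariantly in a proper
injective space $X$ on which $G$ acts geometrically.
\item[(2)] Let $X$ be injective. To every $f:X\to\BR$ satisfying $f(p)+f(q)\geq d(p,q)$ for all $p,q$, one can attach a point
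$\pi(f)\in X$, equivariantly under isometries, such that $d(\pi(f),\cdot)\leq f$ and $d(\pi(f),\pi(f'))\leq\sup|f-f'|$.
\end{itemize}
\end{theo}

In the next two lemmas, $G$ and $X$ are as in (1).

\begin{lemma}
\label{select}
Let $K$ be a subgroup of $G$, and let $\nu:K\to\BR_{\geq0}$ be symmetric and subadditive, with $\nu(1)=0$. Suppose that
points $p_i$ and radii $r_i$ satisfy
$$d(p_i,kp_{i'})\leq r_i+r_{i'}+\nu(k)\quad\text{for all $i$, $i'$ and $k\in K$.}$$
Then the balls $B(p_i,r_i)$ have a common point $q$ such that $d(q,kq)\leq\nu(k)$ for all $k\in K$.
\end{lemma}

\begin{proof}
Let $f(p):=\inf_{i,k}\,(d(p,kp_i)+r_i+\nu(k))$. The hypothesis gives $f(p)+f(p')\geq d(p,p')$. We have $f(p_i)\leq r_i$ and
$|f\circ k-f|\leq\nu(k)$. Take $q:=\pi(f)$.
\end{proof}

The following is closely related to Sine's theorem on approximate fixed points \cite{sine}.

\begin{lemma}
\label{displace}
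Let $S\subset G$ be finite. If the set
$$Y:=\{p\in X\mid d(p,sp)\leq R\text{ for all }s\in S\}$$
is not empty, it is injective, and $Z(S)$ acts geometrically on it.
\end{lemma}

\begin{proof}
For injectivity, apply Lemma \ref{select} to $K=\langle S\rangle$, with $\nu$ equal to $R$ times the word length. Fix
$o\in X$. Every $p\in Y$ is at bounded distance from some $go$, and the family $(g^{-1}sg)_{s\in S}$ then takes finitely many
values. Two elements $g$ which give the same family lie in the same coset $Z(S)g$. So $Y$ is at bounded distance from $Z(S)o$.
\end{proof}

\subsection{Dehn twists}
\label{twists}
We use the following standard facts \cite{FM}.

A mapping class which commutes with a non-zero power of the twist about an essential curve preserves this curve. Non-zero powers of
two such twists commute if and only if the curves can be made disjoint.

The twists about the curves of a multicurve and about the boundary components form a basis of a free abelian group. The stabilizer of
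the multicurve, divided by this group, embeds in the mapping class group of the cut surface, all of whose holes are viewed as
punctures. The latter group is finite for a pants decomposition. It is virtually free if one component is a four-holed sphere and
the others are pairs of pants.

In a four-holed sphere, the product of the four boundary twists is a product of three twists about essential curves (the lantern
relation). The twist about a puncture is trivial.

\end{document}
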